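\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{pa}[thm]{}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}\newcommand{\bB}{\mathbf B}\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}\newcommand{\bV}{\mathbf V}\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}\newcommand{\bS}{\mathbf S}\newcommand{\bQ}{\mathbf Q}
\newcommand{\sS}{\mathscr S}\newcommand{\sD}{\mathscr D}\newcommand{\sB}{\mathscr B}
\newcommand{\sT}{\mathscr T}\newcommand{\sL}{\mathscr L}
\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}\newcommand{\CC}{\mathbb C}\newcommand{\EE}{\mathbb E}
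\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Uch}{Uch}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\rk}{rk}

\title{Lusztig Induction, Twisted Traces, and Jordan Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lusztig's Jordan decomposition matches the irreducible characters of a finite reductive group $\bG^F$ in the series of a semisimple element $s$ with the unipotent characters of $C_{\bG^\star}(s)^F$, where the centraliser may be disconnected. It has long been expected that these bijections can be chosen to commute with Lusztig induction. We prove this for every connected reductive group $\bG$ and every Frobenius endomorphism $F$. No assumption is made on the centre of $\bG$, the characteristic, or the size of the field.
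\end{abstract}

\maketitle

\section{Introduction}

\begin{pa}
Let $\bG$ be a connected reductive group over $\overline{\mathbb F}_p$, let $F$ be the Frobenius endomorphism of an $\mathbb F_q$-structure on $\bG$, and let $(\bG^\star,F)$ be a dual pair. This article is about the decomposition of Lusztig induction $R_\bL^\bG$ into irreducible characters. That decomposition underlies $d$-Harish-Chandra theory and the description of the blocks of $\bG^F$. We ask whether it can always be reduced to the case of unipotent characters.
\end{pa}

\begin{pa}\label{pa:induction}
The question involves disconnected groups. Let $\bC$ be a reductive group with Frobenius endomorphism $F$, let $\bV$ be the unipotent radical of a parabolic subgroup of $\bC^\circ$, and let $\bM\leqslant N_\bC(\bV)$ be an $F$-stable subgroup such that $\bM^\circ$ is a Levi complement of that parabolic subgroup. The alternating sum of the compactly supported cohomology groups of
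\begin{equation}\label{eq:variety}
\{g\bV\in\bC/\bV\mid g^{-1}F(g)\in\bV F(\bV)\}
\end{equation}
defines Lusztig induction $R_\bM^\bC$ and its adjoint ${}^*R_\bM^\bC$, compare \cite{DM94}. We write $\Uch(\bC^F)$ for the set of irreducible characters lying over unipotent characters of $\bC^{\circ F}$.
\end{pa}

\begin{pa}
Let $s\in\bG^{\star F}$ be semisimple, with rational Lusztig series $\cE(\bG^F,s)$. Put $\epsilon_{\bG,s}=\epsilon_\bG\epsilon_{C^\circ_{\bG^\star}(s)}$, where $\epsilon_\bG$ is $-1$ raised to the $\mathbb F_q$-rank of $\bG$. A \emph{Jordan decomposition} is a bijection $J_\bG:\cE(\bG^F,s)\to\Uch(C_{\bG^\star}(s)^F)$ such that
\begin{equation}\label{eq:jordan}
\langle\chi,R_{\bS^\star}^\bG(s)\rangle=\epsilon_{\bG,s}\langle J_\bG(\chi),R_{\bS^\star}^{C_{\bG^\star}(s)}(1)\rangle
\end{equation}
for all $\chi$ and all $F$-stable maximal tori $\bS^\star\ni s$. Lusztig proved that such bijections exist \cite{L84,L88}. The \emph{commutation problem} asks whether they can be chosen so that
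\begin{equation}\label{eq:commute}
\epsilon_{\bG,s}\,J_\bG\circ R_\bL^\bG=\epsilon_{\bL,s}\,R_{C_{\bL^\star}(s)}^{C_{\bG^\star}(s)}\circ J_\bL
\end{equation}
on $\cE(\bL^F,s)$, for all dual $F$-stable Levi subgroups $\bL$ and $\bL^\star\ni s$. The two inductions are taken with respect to corresponding parabolic subgroups $\bP$ and $\bP^\star$. On the right, $\bV$ is the centraliser of $s$ in the unipotent radical of $\bP^\star$.
\end{pa}

\begin{pa}
We recall the earlier work. For classical groups with connected centre, \eqref{eq:commute} goes back to Fong--Srinivasan \cite{FS}, who built on work of Asai and Shoji. For simple groups with connected centre it has been checked case by case, apart from certain series in type $\mathsf E_8$, see \cite[\S4.7]{GM}. The Mackey formula needed there now holds in general, by Bonnaf\'e--Michel \cite{BM} and Cotner \cite{Cot}. When the centre is disconnected, \eqref{eq:jordan} cannot distinguish characters that are conjugate under a diagonal automorphism, and much less is known. Bonnaf\'e \cite{Bon} and Cabanes \cite{Cab} treat special linear and unitary groups, the former for large $q$. Arote--Mishra \cite{AM} study the compatibility with Harish-Chandra induction, which is the case where $\bP$ is $F$-stable.
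\end{pa}

\begin{pa}\label{pa:semisimple}
Our main result solves the problem in general. The \emph{semisimple characters} in $\cE(\bG^F,s)$ are the irreducible constituents of $\sum_wR^\bG_{\bS^\star_w}(s)$, where $w$ runs over the Weyl group of $C^\circ_{\bG^\star}(s)$ and $\bS_w^\star$ is a torus of type $w$. They form a single orbit under diagonal automorphisms, see \cite[\S15]{Bon}. Choosing one of them will fix all the bijections at once.
\end{pa}

\begin{thm}\label{thm:main}
One can attach to every pair of dual groups $(\bG,F)$ and $(\bG^\star,F)$, every semisimple $s\in\bG^{\star F}$, and every semisimple character $\rho\in\cE(\bG^F,s)$, a Jordan decomposition
\[
J_\rho:\cE(\bG^F,s)\to\Uch(C_{\bG^\star}(s)^F)
\]
with $J_\rho(\rho)=1$, in such a way that the following holds. If $\bL$ and $\bL^\star\ni s$ are dual $F$-stable Levi subgroups, then the projection $\rho_\bL$ of $\epsilon_{\bG,s}\epsilon_{\bL,s}{}^*R_\bL^\bG(\rho)$ to the span of $\cE(\bL^F,s)$ is a semisimple character, and
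\[
\epsilon_{\bG,s}\,J_\rho\circ R_\bL^\bG=\epsilon_{\bL,s}\,R_{C_{\bL^\star}(s)}^{C_{\bG^\star}(s)}\circ J_{\rho_\bL}.
\]
\end{thm}

Lusztig restriction is transitive, and it is independent of the parabolic subgroup by \cite{BM,Cot}. Hence $(\rho_\bM)_\bL=\rho_\bL$ whenever $\bL\leqslant\bM$. If $Z(\bG)$ is connected, then each series of $\bG$, or of one of its Levi subgroups, contains exactly one semisimple character. We obtain the following.

\begin{cor}
For fixed $\rho$, the bijections $J_{\rho_\bM}$ and $J_{\rho_\bL}$ satisfy \eqref{eq:commute} for every inclusion $\bL\leqslant\bM$ of $F$-stable Levi subgroups of $\bG$ with duals $s\in\bL^\star\leqslant\bM^\star$. For groups with connected centre there is a single family of Jordan decompositions that commutes with all Lusztig induction maps.
\end{cor}

\begin{rem}
The theorem covers the spin groups, the simply connected groups of types $\mathsf E_6$ and $\mathsf E_7$, and all series of $\mathsf E_8(q)$. The proof does not distinguish between types. We do not consider Suzuki and Ree groups. Nor do we claim that, when $Z(\bG)$ is connected, our bijections are those singled out by Digne--Michel \cite{DM90}.
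\end{rem}

\begin{pa}
The strategy has a parallel in the work of Taylor and Tiep on character bounds \cite{TT}. They control Lusztig induction from a non-split Levi subgroup in two steps. First they express it through endomorphism algebras of semisimple complexes, which do not depend on $F$. Then they replace $F$ by a more convenient Frobenius endomorphism. Their complexes are character sheaves, and returning from these to characters requires two hypotheses. We carry out two analogous steps in the Hecke category, where no hypothesis is needed. It turns out that $\bG$ and $C_{\bG^\star}(s)$ give the same family of algebras, specialised at $q^{-1}$ and at $q$ respectively. Passing to powers of $F$, a device taken from \cite{TT}, shows that this family is flat, and we can then move from one value to the other.
\end{pa}

\begin{pa}
Several other ideas are borrowed. Our main input is the endoscopy theorem of Lusztig--Yun \cite{LY}, who deduce from it a categorical Jordan decomposition for each two-sided cell. The description of representations of $\bG^F$ by a twisted centre or trace of the Hecke category is due to Lusztig \cite{L15} and, in derived form, to Eteve \cite{E1}, Zhu \cite{Zhu} and Gaitsgory--Rozenblyum--Varshavsky \cite{GRV}. Theorem \ref{thm:traces} is an additive version of this description, which we prove directly. Eteve \cite{E2} treats $q$ as a variable in such a trace, for unipotent representations of groups with connected centre, and defines a generic Lusztig induction there. Our deformed traces are of the kind studied in \cite{BPW}, and our coresolutions are those of \cite{AR}. Rigidifying a Hecke category by its Whittaker module is also a known device, compare \cite{DLYZ}.
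\end{pa}

\subsection*{Outline of the Paper}

\begin{pa}
In Section \ref{sec:proof} we deduce Theorem \ref{thm:main} from three statements, which occupy the rest of the paper. Sections \ref{sec:hecke} and \ref{sec:soergel} introduce the Hecke categories attached to $\bG$ and $\bG^\star$ and compare them. In Sections \ref{sec:traces} and \ref{sec:characters} we identify irreducible characters with simple traces on these categories. Section \ref{sec:comparison} describes Lusztig induction in these terms. We change the Frobenius endomorphism in Section \ref{sec:changing}, and we show in Section \ref{sec:unique} that the resulting bijection depends only on $\rho$.
\end{pa}

\begin{pa}[Notation]\label{pa:notation}
We fix a prime $\ell\neq p$, identify $\overline{\mathbb Q}_\ell$ with $\CC$, and trivialise Tate twists. Varieties are tacitly replaced by their perfections. This does not affect sheaves, and it makes $F$ invertible.

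Let $\bT\leqslant\bB$ and $\bT^\star\leqslant\bB^\star$ be $F$-stable Borel pairs in duality, with common Weyl group $W$. We put
\[
\sigma=F\ \text{ on }\bG,\qquad\sigma=F^{-1}\ \text{ on }\bG^\star.
\]
These induce the same automorphism of $W$. Note that the variety \eqref{eq:variety} is unchanged when $F$ is replaced by $F^{-1}$. Duality gives a bijection $t\mapsto\sL_t$ from $\bT^\star$ to the Kummer local systems on $\bT$, which is equivariant for $W$ and $\sigma$. We normalise it so that, if $w\sigma(t)=t$, the character of $\bT^{w\sigma}$ given by $\sL_t$ is the one attached to $t$.

A \emph{Levi datum} is a pair $(I,w)$, with $I$ a set of simple roots and $w\in W$, such that $\dot w\sigma$ stabilises the standard Levi subgroup $\bL_I$ and its Borel subgroup $\bB\cap\bL_I$. Every dual pair $\bL\leqslant\bP$, $\bL^\star\leqslant\bP^\star$ is obtained by conjugation from the standard subgroups of type $I$ for some Levi datum, with $\sigma$ becoming $\dot w\sigma$. We identify them accordingly.
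\end{pa}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{pa}
Let $\mathfrak o\subseteq\bT^\star$ be a finite set stable under $W$ and $\sigma$, and consider the elements $s\in\bG^{\star F}$ that are $\bG^\star$-conjugate into $\mathfrak o$. Let $\cI(\bG)$ be the union of their series $\cE(\bG^F,s)$. Let $\cI^\star(\bG)$ be the set of $\bG^{\star F}$-classes of pairs $(s,\psi)$ with $\psi\in\Uch(C_{\bG^\star}(s)^F)$. A Levi datum gives maps
\[
\mathrm R:\mathbb Z\cI(\bL)\to\mathbb Z\cI(\bG),\qquad\mathrm R^\star:\mathbb Z\cI^\star(\bL)\to\mathbb Z\cI^\star(\bG),
\]
namely $\mathrm R=R_\bL^\bG$ and $\mathrm R^\star(s,\psi)=(s,R_{C_{\bL^\star}(s)}^{C_{\bG^\star}(s)}\psi)$.
\end{pa}

\begin{pa}
In Section \ref{sec:hecke} we define monoidal categories $\sS(\bG)$ and $\sS^\star(\bG)$ on which $\sigma$ acts. A \emph{trace} on one of them is a functor $f$ to vector spaces together with coherent maps $f(Z*M)\to f(M*\sigma Z)$, see \ref{pa:trace}. A Levi datum gives a restriction map $\res$ from traces for $\bG$ to virtual traces for $\bL$, see \ref{pa:res}. The next two results are proved in Sections \ref{sec:characters} and \ref{sec:comparison}. Both also hold with $\sS^\star$, $\cI^\star$, $\mathrm R^\star$ in place of $\sS$, $\cI$, $\mathrm R$.
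\end{pa}

\begin{thm}\label{thm:traces}
The category of traces on $\sS(\bG)$ is semisimple, and there is a bijection $\chi\mapsto f_\chi$ from $\cI(\bG)$ to the isomorphism classes of simple traces.
\end{thm}

\begin{thm}\label{thm:comparison}
There are signs $\varepsilon_\chi$, equal to $1$ when the group is a torus, such that for every Levi datum and every $\chi\in\cI(\bG)$ we have
\[
\res[f_\chi]=\sum_{\eta\in\cI(\bL)}\varepsilon_\chi\varepsilon_\eta\langle\chi,\mathrm R\eta\rangle[f_\eta].
\]
\end{thm}

The two categories are related by \emph{endoscopic equivalences} $\EE$, defined in \ref{pa:endoscopic}. In \ref{pa:path} we attach to each $\EE$ a bijection $J_\EE$ between simple traces, which we also view as a bijection $\cI(\bG)\to\cI^\star(\bG)$. The following is proved in Sections \ref{sec:changing} and \ref{sec:unique}.

\begin{thm}\label{thm:transfer}
Endoscopic equivalences exist, and the bijections $J_\EE$ have the following properties.
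\begin{enumerate}
\item[(a)] The set of all $J_\EE$ is stable under composition with diagonal automorphisms of $\bG^F$.
\item[(b)] If $\bG$ is a torus, then $J_\EE$ sends the character attached to $t$ to $(t,1)$.
\item[(c)] For every Levi datum there is an endoscopic equivalence $\EE_\bL$ for $\bL$ with $\res\circ J_\EE=J_{\EE_\bL}\circ\res$.
\item[(d)] If $J_\EE^{-1}(s,1)=J_{\EE'}^{-1}(s,1)$, then $J_\EE^{-1}(s,\psi)=J_{\EE'}^{-1}(s,\psi)$ for all $\psi$. Here $\EE$ and $\EE'$ may be defined using different sets $\mathfrak o$ and different Borel pairs.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\mathfrak o$ meeting the class of $s$, and put $J=J_\EE$ and $J_\bL=J_{\EE_\bL}$. By Theorem \ref{thm:comparison} and Theorem \ref{thm:transfer}(c) we have
\begin{equation}\label{eq:key}
\varepsilon_\chi\varepsilon_\eta\langle\chi,\mathrm R\eta\rangle=\varepsilon_{J\chi}\varepsilon_{J_\bL\eta}\langle J\chi,\mathrm R^\star J_\bL\eta\rangle
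\end{equation}
for all $\chi\in\cI(\bG)$ and $\eta\in\cI(\bL)$.

First let $\bL$ be a torus. Every $\chi\in\cE(\bG^F,s)$ occurs in some $R^\bG_{\bS^\star}(s)$. So (b) and \eqref{eq:key} show that $J\chi$ has the form $(s,\psi)$, and that \eqref{eq:jordan} holds with $\varepsilon_\chi\varepsilon_{J\chi}$ in place of $\epsilon_{\bG,s}$. By the formula for the regular character \cite[7.5]{DL}, the degrees $\chi(1)$ and $\psi(1)$ are positive multiples of
\[
\epsilon_\bG\sum_{\bS^\star\ni s}\epsilon_{\bS^\star}\langle\chi,R^\bG_{\bS^\star}(s)\rangle
\qquad\text{and}\qquad
\epsilon_{C^\circ_{\bG^\star}(s)}\sum_{\bS^\star\ni s}\epsilon_{\bS^\star}\langle\psi,R^{C_{\bG^\star}(s)}_{\bS^\star}(1)\rangle
\]
respectively, the sums being over all $F$-stable maximal tori containing $s$. Both degrees are positive, so $\varepsilon_\chi\varepsilon_{J\chi}=\epsilon_{\bG,s}$. Thus $J$ restricts to a Jordan decomposition on each series. The same applies to $J_\bL$, so \eqref{eq:key} is exactly \eqref{eq:commute}.

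In the setting of \ref{pa:induction} we have ${}^*R_\bM^\bC(1)=1$. Indeed, the variety \eqref{eq:variety} may be replaced by $\{g\mid g^{-1}F(g)\in F(\bV)\}$, whose quotient by $\bC^F$ is the affine space $F(\bV)$. Hence $J^{-1}(s,1)$ has multiplicity $\epsilon_{\bG,s}$ in every $R^\bG_{\bS^\star}(s)$, so it is semisimple. By (a) and \ref{pa:semisimple} we may choose $\EE$ so that it is $\rho$. We define $J_\rho$ to be the restriction of $J$ to $\cE(\bG^F,s)$. By (d) this depends only on $\rho$.

Finally, \eqref{eq:commute} and ${}^*R(1)=1$ give $\rho_\bL=J_\bL^{-1}(s,1)$. So $\rho_\bL$ is semisimple and $J_\bL$ restricts to $J_{\rho_\bL}$, as required.
\end{proof}

\section{Hecke Categories and Even Complexes}\label{sec:hecke}

\begin{pa}
We treat two cases at once, and mark objects of the second case with a star when necessary. For $t,u\in\mathfrak o$ we set:
\begin{enumerate}
\item[(A)] ${}_t\bH_u=\bG$ and $\bB_t=\bB$, equipped with the pullback of $\sL_t$;
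\item[(B)] ${}_t\bH_u=\{g\in\bG^\star\mid gug^{-1}=t\}$ and $\bB_t=C_{\bB^\star}(t)$, equipped with the trivial local system.
\end{enumerate}
Let ${}_t\sD_u$ be the bounded derived category of complexes on ${}_t\bH_u$ that are equivariant for $\bB_t$ on the left and $\bB_u$ on the right, against these local systems, see \cite[\S2]{LY}. Convolution makes $\sD=\bigoplus_{t,u}{}_t\sD_u$ monoidal, with unit $\bigoplus_t1_t$. Direct image by $\sigma$ is a monoidal autoequivalence, again denoted by $\sigma$, which takes ${}_t\sD_u$ to ${}_{\sigma t}\sD_{\sigma u}$.

Let $V$ be the complexified character group of $\bT$ in case (A) and of $\bT^\star$ in case (B). Let $R=\mathrm{Sym}(V)$, with $V$ in degree $2$. Writing $\Hom^\bullet(X,Y)=\bigoplus_n\Hom(X,Y[n])$, we have $\Hom^\bullet(1_t,1_t)=R$. So each $\Hom^\bullet(X,Y)$ is an $R$-bimodule. For $y\in W$ let $R_y$ be $R$ with its right action twisted by $y$.

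The spaces $V$ and $V^\star$ are contragredient representations of $W\rtimes\langle\sigma\rangle$, and
\begin{equation}\label{eq:scalars}
\sigma=q^{-1}\phi\ \text{ on }V,\qquad\sigma=q\phi\ \text{ on }V^\star,
\end{equation}
where $\phi$ has finite order.
\end{pa}

\begin{pa}
The double cosets that carry nonzero objects of ${}_t\sD_u$ are the $\bB_t\dot y\bB_u$ with $y$ in ${}_tW_u=\{y\mid y(u)=t\}$. In case (B) these are the nonempty intersections of ${}_t\bH_u$ with the Bruhat cells of $\bG^\star$. Each carries one irreducible equivariant local system. We place it in degree $0$ and denote its $!$-extension, $*$-extension and intersection complex by $\Delta_y$, $\nabla_y$ and $E_y$.

An object is \emph{$*$-even} if its $*$-restrictions to double cosets have no odd cohomology. Equivalently, it is an iterated extension of even shifts of the $\Delta_y$. We define \emph{$!$-even} objects dually. Let $\sS=\sS(\bG)$ be the category of finite sums of even shifts of the $E_y$, with morphism spaces $\Hom^\bullet$.

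Let $W_t$ be the Weyl group of $C^\circ_{\bG^\star}(t)$, with simple reflections determined by $\bB^\star$. A \emph{block} is a coset $\beta\in W_t\backslash{}_tW_u$, the pair $(t,u)$ being part of the data. Blocks form a groupoid under multiplication. Each has a unique element $w_\beta$ of minimal length, and $w_{\beta\gamma}=w_\beta w_\gamma$. Let $\sS_\beta$ be generated by the $E_y$ with $y\in\beta$.
\end{pa}

\begin{pa}
A \emph{graded category} is a linear category with graded morphism spaces. When comparing two of them we adjoin formal shifts of objects by all integers, without introducing signs. A \emph{graded monoidal functor} preserves degrees and has monoidal constraints of degree $0$. Isomorphisms between such functors are required to be homogeneous on each block. For $v\in\CC^\times$ we write $v^{\deg}$ for the monoidal functor that fixes objects and multiplies morphisms of degree $n$ by $v^n$.
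\end{pa}

\begin{pa}\label{pa:facts}
We use the following facts. In case (A) they are in \cite[\S\S3--5 and \S9]{LY}. Case (B) follows, by translation, from the case of the trivial local system on $C^\circ_{\bG^\star}(t)$, where they are due to Kazhdan--Lusztig, Springer and Soergel.
\begin{enumerate}
\item[(H1)] Each $E_y$ is $*$-even and $!$-even. The bimodule $\Hom^\bullet(\Delta_x,\nabla_y)$ is $R_y$ if $x=y$ and is zero otherwise.
\item[(H2)] The category $\sS$ is closed under convolution and is rigid. Convolution with an object of $\sS$, on either side, preserves $*$-even objects and $!$-even objects.
\item[(H3)] We have $\sS=\bigoplus_\beta\sS_\beta$ and $\sS_\beta*\sS_\gamma\subseteq\sS_{\beta\gamma}$. The object $E_{w_\beta}$ is invertible. Up to shift, $E_y*E_{w_\beta}\cong E_{yw_\beta}$ and $E_{w_\beta}*E_y\cong E_{w_\beta y}$ whenever the blocks are composable.
\item[(H4)] There is a graded monoidal equivalence from $\sS_{W_t}$ to the category of Soergel $R$-bimodules for $W_t$. It is the identity on $R$, and it sends $E_y$ to a shift of the indecomposable bimodule indexed by $y$.
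\end{enumerate}
For (H2), recall that $\sS$ is generated by the $E_y$ with $y$ a simple reflection of $W$. Each of these is either clean and invertible, or acts by push and pull along a $\mathbb P^1$-bundle.

By (H1), if $X$ is $*$-even and $Y$ is $!$-even, then $\Hom^\bullet(X,Y)$ vanishes in odd degrees and has a finite filtration by shifts of bimodules $R_y$. We refer to this as \emph{parity}.
\end{pa}

\begin{lem}\label{lem:tower}
Let $X$ be $*$-even and supported on a closed union $\Sigma$ of double cosets. Then there are distinguished triangles $X^i\to C^i\to X^{i+1}\to$ for $i\geqslant0$, supported on $\Sigma$, such that $X^0=X$, each $C^i$ lies in $\sS$, each $X^i$ is $*$-even, and $X^i=0$ for large $i$. The dual statement holds for $!$-even objects.
\end{lem}

\begin{proof}
Call such a sequence of triangles a \emph{tower}. Suppose that $X_1\to X\to X_2\to$ is distinguished and that $X_1$ and $X_2$ have towers. By parity $X_1\to C_1^0$ extends to $X$, which gives a map $X\to C_1^0\oplus C_2^0$. As $\Hom(X_1[1],C_2^0)=0$, the given map $X_2\to C_2^0$ is the only one that completes this to a morphism of triangles. The $3\times3$ lemma then yields a triangle $X_1^1\to X^1\to X_2^1\to$, where $X^1$ is the cone. Iterating, we get a tower for $X$.

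It remains to treat $\Delta_y$. The cone of $\Delta_y\to E_y$ is $*$-even and supported on smaller double cosets, so we conclude by induction.
\end{proof}

\section{Soergel Bimodules and Endoscopic Equivalences}\label{sec:soergel}

\begin{pa}
For a block $\beta\subseteq{}_tW_u$, let $\sB_\beta$ be the graded category of bimodules $M\otimes_RR_{w_\beta}$, with $M$ a Soergel bimodule for $W_t$. Its indecomposable objects are indexed, up to shift, by the elements of $\beta$. Tensor product over $R$ makes $\sB=\bigoplus_\beta\sB_\beta$ monoidal, and $\sigma$ acts on $\sB$ by twisting bimodules. Put
\[
D_\beta=R\otimes_{R^{W_t}}R_{w_\beta}.
\]
This is the indecomposable object indexed by the longest element of $\beta$. Evaluation at $1$ gives $\Hom(D_\beta,M)=M$ for all $M\in\sB_\beta$.

Twisting by the scalar $v^2\in\mathrm{GL}(V)$ is monoidally isomorphic to $v^{\deg}$. An isomorphism is given by $m\mapsto v^{\deg m}m$.
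\end{pa}

\begin{prop}\label{prop:soergel}
In both cases there is a graded monoidal equivalence $\HH:\sS\to\sB$ that is the identity on $R$ and preserves the indexing of indecomposable objects, together with a monoidal isomorphism $\HH\sigma\cong\sigma\HH$.
\end{prop}

\begin{proof}
(a) We first find shifts $\xi_\beta$ of $E_{w_\beta}$ and isomorphisms of degree $0$
\begin{equation}\label{eq:splitting}
\xi_{\beta\gamma}\cong\xi_\beta*\xi_\gamma,\qquad\sigma\xi_\beta\cong\xi_{\sigma\beta},
\end{equation}
such that the former are associative and unital and the latter are compatible with them. In case (B) we take the constant sheaves on $\bB_t\dot w_\beta=\dot w_\beta\bB_u$, with the evident isomorphisms.

In case (A) let $\bU^-$ be the unipotent radical of the Borel subgroup opposite to $\bB$. Choose a homomorphism $\bU^-\to\mathbb G_a$ that commutes with $F$ and is nontrivial on each negative simple root subgroup. Pull back along it a nontrivial Artin--Schreier sheaf defined over $\mathbb F_q$. Consider the complexes on $\bG$ that are equivariant for $\bU^-$ on the left against this sheaf, and for $(\bB,\sL_t)$ on the right. Only the open cell carries such complexes, so the stalk at $1$ identifies this category with the derived category of vector spaces. Let $\Omega_t$ be the object with stalk $\CC$.

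For $K\in{}_t\sD_u$ we then have $\Omega_t*K=\omega(K)\otimes\Omega_u$ for a graded vector space $\omega(K)$. This defines a graded monoidal functor $\omega$ on $\sS$. The canonical isomorphisms $\sigma\Omega_t\cong\Omega_{\sigma t}$ give a monoidal isomorphism $\omega\sigma\cong\omega$. As $E_{w_\beta}$ is invertible, $\omega(E_{w_\beta})$ is a line. Choose the shift $\xi_\beta$ so that this line lies in degree $0$, and choose a basis vector of it, the canonical one if $\xi_\beta=1_t$. By (H3), and since $\End(\xi_\beta)\cong R$, there are unique isomorphisms \eqref{eq:splitting} that respect the basis vectors. Their uniqueness gives all the compatibilities.

(b) By (H3) and (H4) there is a shift $\Theta_\beta$ of the indecomposable object indexed by the longest element of $\beta$, and a map $e_\beta:\Theta_\beta\to\xi_\beta$ of degree $0$, such that $e_\beta$ generates $\Hom(\Theta_\beta,\xi_\beta)\cong R$. The pair $(\Theta_\beta,e_\beta)$ is unique up to a unique isomorphism. Following \cite{LY}, we put $\HH=\Hom(\Theta_\beta,-)$ on $\sS_\beta$.

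Suppose first that $\beta=W_t$. Under (H4), the pair becomes $D=R\otimes_{R^{W_t}}R$ with its multiplication map, so $\HH$ is the equivalence of (H4). Every tensor power of $D$ is one-dimensional in degree $0$. So it receives a unique map of degree $0$ from $D$ that is compatible with the maps to $R$. The map $D\to D\otimes_RD$ sends $1$ to $1\otimes1$, so it induces the monoidal structure of this equivalence.

For general blocks, uniqueness gives $\Theta_{W_t}*\xi_\beta\cong\Theta_\beta\cong\xi_\beta*\Theta_{W_u}$. Thus $\HH(K*\xi_\beta)=\HH(K)\otimes_RR_{w_\beta}$ for $K\in\sS_{W_t}$, and $\HH$ is an equivalence $\sS_\beta\to\sB_\beta$. Moving all the invertible objects $\xi$ to the right reduces the following statements to the previous paragraph:
\begin{itemize}
\item there is a unique map $\Theta_{\beta\gamma}\to\Theta_\beta*\Theta_\gamma$ of degree $0$ lying over \eqref{eq:splitting};
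\item it induces isomorphisms $\HH(K)\otimes_R\HH(K')\to\HH(K*K')$;
\item the same uniqueness holds for three factors.
\end{itemize}
The last statement and (a) give associativity. Finally, \eqref{eq:splitting} lifts uniquely to $\sigma\Theta_\beta\cong\Theta_{\sigma\beta}$. This gives $\HH\sigma\cong\sigma\HH$, which is monoidal by the same uniqueness.
\end{proof}

\begin{pa}\label{pa:endoscopic}
An \emph{endoscopic equivalence} is a graded monoidal equivalence $\EE:\sS\to\sS^\star$, together with a monoidal isomorphism
\[
\EE\circ\sigma\cong\sigma\circ q^{-\deg}\circ\EE,
\]
subject to two conditions. It must send each $E_y$ to a shift of $E_y^\star$. It must also act on all the rings $\End(1_t)$ through a single isomorphism $V\to V^\star$ that commutes with $W$ and $\phi$.

Such an isomorphism exists, since the finite group $\langle W,\phi\rangle$ preserves a positive definite form on the character lattice. It identifies $\sB$ with $\sB^\star$, and by \eqref{eq:scalars} the two actions of $\sigma$ then differ by twisting by the scalar $q^{-2}$. So Proposition \ref{prop:soergel} shows that endoscopic equivalences exist.
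\end{pa}

\section{Twisted Traces}\label{sec:traces}

\begin{pa}\label{pa:trace}
Let $v\in\CC^\times$. A \emph{$v$-trace} on $\sS$ is a linear functor $f$ to finite-dimensional ungraded vector spaces, together with maps $\tau_{Z,M}:f(Z*M)\to f(M*\sigma Z)$. These must be natural in $M$ and satisfy
\begin{gather*}
\tau_{1,M}=\mathrm{id},\qquad\tau_{Z*Z',M}=\tau_{Z',M*\sigma Z}\circ\tau_{Z,Z'*M},\\
\tau_{Z',M}\circ f(c*1)=v^{\deg c}f(1*\sigma c)\circ\tau_{Z,M}
\end{gather*}
for all homogeneous $c:Z\to Z'$. A \emph{trace} is a $1$-trace. Thus a $v$-trace is a trace for the autoequivalence $\sigma\circ v^{\deg}$. In particular, an endoscopic equivalence identifies the traces on $\sS$ with the $q^{-1}$-traces on $\sS^\star$.

Writing $1=\bigoplus1_t$, we see that a $v$-trace vanishes on ${}_t\sS_u$ unless $u=\sigma t$.
\end{pa}

\begin{pa}\label{pa:symbols}
Now regard $v$ as an indeterminate. Let $\Lambda$ be obtained from $\CC[v^{\pm1}]$ by inverting $\det(1-v^2x\sigma\mid V)$ for all $x\in W$. Let $\sT$ be the $\Lambda$-linear category obtained from $\Lambda\otimes\sS$ by adjoining morphisms $\tau_{Z,M}:Z*M\to M*\sigma Z$, subject to the relations above. Let $\cA$ be the endomorphism algebra in $\sT$ of the sum of all the $E_y$ in the categories ${}_t\sS_{\sigma t}$. For a point $v$ of $\operatorname{Spec}\Lambda$, the $v$-traces are the finite-dimensional modules over the specialisation $\cA_v$. By \eqref{eq:scalars}, $v=1$ is such a point.

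A \emph{symbol} is a morphism in $\sT$ of the form
\[
K\xrightarrow{\ a\ }Z*M\xrightarrow{\ \tau\ }M*\sigma Z\xrightarrow{\ b\ }K'
\]
with $a$ and $b$ in $\sS$. To it we attach the map $n=(1*b)(a*1):K*\sigma Z\to Z*K'$. Since $Z*-$ has a left adjoint $Z^\vee*-$, naturality in $M$ lets us assume that $M=Z^\vee*K$ and that $a$ is the unit. Hence every $n$ occurs, and the symbol depends only on $n$, linearly. We denote it by $[n]$.

Symbols are closed under composition. Indeed, as just observed, a map $M*\sigma Z\to Z'*M'$ can be written as $(1*b)(a*1)$, and then
\[
\tau_{Z'}(1*b)(a*1)\tau_Z=(b*1)\tau_{Z*Z'}(1*a).
\]
So the symbols span all morphisms of $\sT$. For $n:K*\sigma Z'\to Z*K'$ and homogeneous $c:Z\to Z'$, the last relation in \ref{pa:trace} reads
\begin{equation}\label{eq:slide}
[(c*1)n]=v^{\deg c}[n(1*\sigma c)].
\end{equation}
\end{pa}

\begin{pa}\label{pa:N}
Fix $K\in{}_t\sS_{\sigma t}$ and $K'\in{}_u\sS_{\sigma u}$. For $X,Y\in{}_t\sD_u$ put
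\[
N(Y,X)=\Hom^\bullet(K*\sigma X,Y*K'),\qquad N_y=N(\nabla_y,\Delta_y).
\]
By (H2), parity applies to $N(Y,X)$ whenever $X$ is $*$-even and $Y$ is $!$-even.

For $r\in V$ let $\partial_r$ be the operator on $\Lambda\otimes N(Y,X)$ given by the left action of $r$ on $K$, minus $v^2$ times the right action of $\sigma r$ on $K$. The left and right actions of $R$ on $\sigma\Delta_y$ differ by $\sigma(y)$. So $N_y$ has a finite filtration by copies of $R$, on each of which every $\partial_r$ acts as multiplication by $(1-v^2x\sigma)r$, for some $x\in W$. Consequently, as $r$ runs through a basis of $V$, the $\partial_r$ form a regular sequence on $\Lambda\otimes N_y$, and the quotient $\overline N_y$ is $\Lambda$-free of rank $\rk_RN_y$. The same holds after specialising $v$. We put
\[
d(K,K')=\sum_{y\in{}_tW_u}\rk_RN_y.
\]
\end{pa}

\begin{prop}\label{prop:span}
The map $N(E_y,E_y)\to N_y$ is surjective. The $\Lambda$-module $\Hom_\sT(K,K')$ is generated by $d(K,K')$ elements.
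\end{prop}

\begin{proof}
Fix a total order $\preceq$ on $W$ refining the Bruhat order. Let $H_{\preceq y}$ be the span of the symbols with $Z=E_x$ and $x\preceq y$, and define $H_{\prec y}$ likewise. These submodules exhaust $\Hom_\sT(K,K')$.

Consider the triangles $\Delta_y\to E_y\to X\to$ and $Y\to E_y\to\nabla_y\to$. Here $X$ is $*$-even, $Y$ is $!$-even, and both are supported on smaller double cosets. By parity the maps
\[
N(E_y,E_y)\to N(\nabla_y,E_y)\to N_y
\]
are surjective, and their kernels are the images of $N(Y,E_y)$ and $N(\nabla_y,X)$ respectively.

Let $X\to Z'$ and $Z''\to Y$ be the first maps in the towers of Lemma \ref{lem:tower}. By parity, the maps
\[
N(E_y,Z')\to N(\nabla_y,Z')\to N(\nabla_y,X)\qquad\text{and}\qquad N(Z'',E_y)\to N(Y,E_y)
\]
are surjective. Hence the kernel of $N(E_y,E_y)\to N_y$ is the sum of the images of $N(E_y,Z')$ and $N(Z'',E_y)$. By \eqref{eq:slide}, the symbol of any element of this kernel lies in $H_{\prec y}$.

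Next apply \eqref{eq:slide} with $c$ the left action of $r\in V$ on $E_y$. This gives $[\partial_rn]=0$. So $H_{\preceq y}/H_{\prec y}$ is a quotient of $\overline N_y$, and the statement follows.
\end{proof}

\section{Characters as Traces}\label{sec:characters}

\begin{pa}
Let $\cZ$ be the stack of pairs $(t,g)$ with $g\in{}_t\bH_{\sigma t}$, in which $h\in{}_u\bH_t$ is an arrow from $(t,g)$ to $(u,hg\sigma(h)^{-1})$. By the Lang--Steinberg theorem, $\cZ$ is the classifying stack of $\bG^F$ in case (A). In case (B) it is the disjoint union of the classifying stacks of the groups $C_{\bG^\star}(s)^F$, over the rational classes of elements $s$ conjugate into $\mathfrak o$. We identify sheaves on $\cZ$ with representations.

Let $\cZ_t$ be the quotient of ${}_t\bH_{\sigma t}$ by $\sigma$-conjugation under $\bB_t$. The map $\pi_t:\cZ_t\to\cZ$ is smooth and proper. The two twists cancel on the graph of $\sigma$, so an object $K\in{}_t\sD_{\sigma t}$ descends to $\cZ_t$. We put $\ch(K)=\pi_{t*}K$, and we set $\ch=0$ on the other summands of $\sD$.
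\end{pa}

\begin{pa}\label{pa:tau}
The fibre product $\cZ_{t,u}=\cZ_t\times_\cZ\cZ_u$ is the quotient of ${}_t\bH_u\times{}_u\bH_{\sigma t}$ by $\bB_t\times\bB_u$, with projections
\[
p_1(h,m)=hm,\qquad p_2(h,m)=m\sigma(h).
\]
For $Z\in{}_t\sD_u$ and $M\in{}_u\sD_{\sigma t}$, the complex $Z\boxtimes M$ descends to $\cZ_{t,u}$. Its direct images under $p_1$ and $p_2$ are $Z*M$ and $M*\sigma Z$. Pushing forward to $\cZ$ gives a natural isomorphism
\[
\tau_{Z,M}:\ch(Z*M)\cong\ch(M*\sigma Z).
\]
It satisfies the relations of \ref{pa:trace} with $v=1$. For the second relation, all three objects are direct images of one complex on the triple fibre product.

For an irreducible representation $\chi$ on $\cZ$, put $f_\chi(K)=\Hom(\chi,H^*\ch K)$. This is a cohomological functor on $\sD$, and its restriction to $\sS$ is a trace.
\end{pa}

\begin{prop}\label{prop:hom}
Let $K$ and $K'$ be as in \ref{pa:N}. The space $\Hom^\bullet(\ch K,\ch K')$ vanishes in odd degrees and has dimension $d(K,K')$. The functor $\ch$ maps the specialisation of $\Hom_\sT(K,K')$ at $v=1$ isomorphically onto it.
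\end{prop}

\begin{proof}
By adjunction and proper base change, the space is $\Hom^\bullet(p_1^*K,p_2^!K')$. We stratify $\cZ_{t,u}$ by the double coset $\bB_t\dot y\bB_u$ containing $h$, and compute this space using cohomology with supports.

(a) Put $\bB_1=\bB_t$, $\bB_2=\dot y\bB_u\dot y^{-1}$ and $\bB_{12}=\bB_1\cap\bB_2$. Taking $h=\dot y$ and $g=\dot ym$, we identify the stratum of $y$ with the quotient of ${}_t\bH_{\sigma t}$ by $\sigma$-conjugation under $\bB_{12}$. Let $K'_y$ be the translate of $K'$ by $g\mapsto\dot yg\sigma(\dot y)^{-1}$, which is equivariant for $\bB_2\times\sigma\bB_2$. The restriction of $p_2$ to the stratum is smooth. So, up to an even shift, the stratum contributes
\[
G_y=\Hom^\bullet_{\bB_{12}}(K,K'_y),
\]
where $\bB_{12}$ is embedded in $\bB_{12}\times\sigma\bB_{12}$ as the graph of $\sigma$.

Suppose $y(u)\neq t$, which occurs only in case (A). Then the local Hom complex is equivariant under left translation by $\bT$ against a nontrivial Kummer system. Its ordinary cohomology vanishes, hence so does $G_y$.

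Suppose $y(u)=t$. Up to translation and even shifts, $\nabla_y*-$ is right adjoint to forgetting left equivariance from $\bB_1$ to $\bB_{12}$. Similarly, $-*\sigma\Delta_y$ is left adjoint to forgetting right equivariance from $\sigma\bB_2$ to $\sigma\bB_{12}$. Therefore
\[
N_y=\Hom^\bullet_{\bB_{12}\times\sigma\bB_{12}}(K,K'_y).
\]
In computing $N_y$ and $G_y$ we may replace $\bB_{12}$ by its maximal torus. Restriction to the graph of $\sigma$ is then pullback to a torus bundle, whose Chern classes span the operators $\partial_r$ at $v=1$. These form a regular sequence by \ref{pa:N}. The Gysin sequences now show that $N_y\to G_y$ is surjective and that $G_y$ is the specialisation of $\overline N_y$.

Thus every $G_y$ vanishes in odd degrees. Hence $\Hom^\bullet(\ch K,\ch K')$ has a filtration with subquotients $G_y$, and its dimension is $d(K,K')$.

(b) Consider a symbol $b\circ\tau_{E_y,M}\circ a$, with attached element $n\in N(E_y,E_y)$. Its image under $\ch$ is induced by the cohomological correspondence
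\[
p_1^*K\to E_y\boxtimes M\to p_2^!K',
\]
whose two arrows are adjoint to $a$ and $b$. This is supported on the closure of the stratum of $y$. On the stratum it is a composite $K\to M_y\to K'_y$, where $M_y$ is the left translate of $M$ by $\dot y$. The first arrow is the $\bB_{12}\times\sigma\bB_1$-equivariant map adjoint to $K\to\nabla_y*M$. The second is the $\bB_2\times\sigma\bB_{12}$-equivariant map adjoint to $M*\sigma\Delta_y\to K'$. The two adjunctions act on opposite sides, so the composite, viewed as a $\bB_{12}\times\sigma\bB_{12}$-equivariant map, is the image of $n$ in $N_y$.

Hence the class of $\ch[n]$ in $G_y$ is the image of $n$ under $N(E_y,E_y)\to N_y\to G_y$. Both maps are surjective. It follows that the images of the symbols span $\Hom^\bullet(\ch K,\ch K')$. By Proposition \ref{prop:span} the source has dimension at most $d(K,K')$, so the map is an isomorphism.
\end{proof}

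\begin{proof}[Proof of Theorem \ref{thm:traces}]
By Proposition \ref{prop:hom}, $\cA_1$ is the full endomorphism algebra of the representation $\bigoplus H^*\ch(E_y)$. It is therefore semisimple, and the simple traces are the nonzero $f_\chi$, which are pairwise non-isomorphic. The vanishing in odd degrees shows that a given $\chi$ occurs in the $H^i\ch(E_y)$ for only one parity of $i$. We put $\varepsilon_\chi=(-1)^i$. For a torus we have $i=0$.

Thus $f_\chi\neq0$ if and only if $\chi$ occurs in the Euler characteristic of some $\ch(E_y)$, or equivalently of some $\ch(\Delta_y)$. By construction, the latter are the Deligne--Lusztig characters $R^\bG_{\bS^\star}(s)$ in case (A) and $R_{\bS^\star}^{C_{\bG^\star}(s)}(1)$ in case (B). Their constituents form $\cI(\bG)$ and $\cI^\star(\bG)$ respectively.
\end{proof}

\section{A Comparison Theorem for Lusztig Induction}\label{sec:comparison}

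\begin{pa}
Fix a Levi datum $(I,w)$. In this section $\bL\leqslant\bP$ denote the standard subgroups of type $I$, of $\bG$ in case (A) and of $\bG^\star$ in case (B). Inflation identifies $\sS(\bL)$ with the full monoidal subcategory of $\sS$ generated by the $E_y$ with $y\in W_I$.

Put $\bQ=\bP\dot w\sigma(\bP)$, the union of the Bruhat cells indexed by $W_Iw$. Let $j$ denote its inclusion, or that of its intersection with ${}_t\bH_u$. Let $\sS_\leqslant$ and $\sS_<$ consist of the objects of $\sS$ supported on the closure and on the boundary of $\bQ$ respectively. They are specified by the same sets of indices $y$ in the two cases. Both are bimodule categories over $\sS(\bL)$, with the right action taken through $\sigma$.

Pullback along the projection $\bQ\to\bL\dot w\cong\bL$ identifies the category $\sD$ of $\bL$ with the category of equivariant complexes on $\bQ$. Under this identification, right convolution with $\sigma Z$ becomes right convolution with $\dot w\sigma Z$.
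\end{pa}

\begin{lem}\label{lem:quotient}
The functor $j^*$ induces an equivalence of bimodule categories $\sS_\leqslant/\sS_<\to\sS(\bL)$, where the right action on the target is through $\dot w\sigma$.
\end{lem}

\begin{proof}
The functor sends $E_{yw}$ to $E_y$ for $y\in W_I$. Let $i$ be the inclusion of the boundary. For $K,K'\in\sS_\leqslant$, parity gives an exact sequence
\[
0\to\Hom^\bullet(i_*i^*K,K')\to\Hom^\bullet(K,K')\to\Hom^\bullet(j^*K,j^*K')\to0.
\]
By Lemma \ref{lem:tower} and parity, every map $i_*i^*K\to K'$ factors through an object of $\sS_<$.
\end{proof}

\begin{pa}\label{pa:res}
A \emph{coresolution} of $K\in\sS(\bL)$ is a bounded complex $C^0\to C^1\to\cdots$ in $\sS_\leqslant$, together with a map $K\to j^*C^0$, such that
\[
\cdots\to\Hom(C^1,-)\to\Hom(C^0,-)\to\Hom(K,j^*(-))\to0
\]
is an exact sequence of functors on $\sS_\leqslant$. By parity, a tower for $j_!K$ yields a coresolution. As the sequence is a projective resolution, the complex $C^\bullet(K)$ is functorial in $K$ up to homotopy. Convolution with $Z\in\sS(\bL)$ preserves towers, by (H2). So $Z*C^\bullet(K)$ and $C^\bullet(K)*\sigma Z$ are coresolutions of $Z*K$ and $K*\dot w\sigma Z$.

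Consequently, if $f$ is a $v$-trace on $\sS$, then applying $\tau$ termwise makes each functor $K\mapsto H^i(f(C^\bullet(K)))$ into a $v$-trace $f^{(i)}$ on $\sS(\bL)$. We define
\[
\res[f]=\sum_i(-1)^i[f^{(i)}].
\]
By Lemma \ref{lem:quotient}, this construction uses only the bimodule categories $\sS_<\subseteq\sS_\leqslant$.

Let $e=b\circ\tau_{Z,M}\circ a$ be a symbol for $\bL$ from $K$ to itself. Lift $a$ and $b$ to maps $a^\bullet$ and $b^\bullet$ of coresolutions, and put $e^i=b^i\circ\tau_{Z,C^i(M)}\circ a^i$. These are symbols for $\bG$, chosen independently of $f$ and $v$, and
\begin{equation}\label{eq:character}
\operatorname{Tr}(e\mid\res[f])=\sum_i(-1)^i\operatorname{Tr}(e^i\mid f).
\end{equation}
\end{pa}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Let $e$ be as above, with $a$ and $b$ homogeneous, necessarily of even degree. The functor $j_!$ commutes with the two actions of $\sS(\bL)$, and $\tau$ is defined on all of $\sD$. So $e$ acts on $f_\chi(j_!K)$, preserving the parity of the cohomological degree. We compute its supertrace in two ways.

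(a) Choose towers for $j_!K$ and $j_!M$. By parity, $j_!a$ and $j_!b$ extend step by step to morphisms of towers, and we may use these extensions as the lifts $a^\bullet$ and $b^\bullet$. The map $\tau_{Z,-}$ is an isomorphism of triangulated functors. We therefore obtain an endomorphism of the long exact sequence given by applying $f_\chi$ to each triangle $X^i\to C^i\to X^{i+1}\to$. Supertraces are additive in exact sequences, and $f_\chi(C^i)$ lies in the degrees of sign $\varepsilon_\chi$. By \eqref{eq:character}, the supertrace of $e$ is
\[
\varepsilon_\chi\operatorname{Tr}(e\mid\res[f_\chi]).
\]

(b) Let $\mathcal Y$ be the stack of pairs $(t,g)$ with $g\in{}_t\bH_{\sigma t}\cap\bQ$, with arrows given by the elements of ${}_u\bH_t\cap\bP$. There are natural maps
\[
\cZ^\bL\xleftarrow{\ \lambda\ }\mathcal Y\xrightarrow{\ \mu\ }\cZ,
\]
where the superscript refers to $(\bL,\dot w\sigma)$. The pullback of $\cZ^\bL_t$ along $\lambda$ is the substack of $\cZ_t$ defined by $g\in\bQ$. The pullback of $\cZ^\bL_{t,u}$ is the substack of $\cZ_{t,u}$ defined by $h\in\bP$ and $m\in\bQ$. Proper base change in the first square gives a natural isomorphism
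\[
\ch(j_!K)\cong\mu_!\lambda^*\ch^\bL(K),
\]
and base change in the second shows that it commutes with the maps $\tau$ of \ref{pa:tau}.

By the Lang--Steinberg theorem, the nonempty fibres of $(\lambda,\mu)$ are the varieties \eqref{eq:variety}. In case (A) they are those for the pair $(\bG,\bL)$, and in case (B) those for the centralisers of $s$. So $\mu_!\lambda^*$ induces $\mathrm R$, respectively $\mathrm R^\star$, on Grothendieck groups. Decomposing $\ch^\bL(K)$ into isotypic components, we get
\[
f_\chi(j_!K)=\bigoplus_\eta\Hom(\chi,H^*\mu_!\lambda^*\eta)\otimes f_\eta(K),
\]
with $e$ acting on the second factors. Its supertrace is therefore $\sum_\eta\langle\chi,\mathrm R\eta\rangle\,\varepsilon_\eta\operatorname{Tr}(e\mid f_\eta)$.

The symbols span the semisimple algebra $\cA_1$ of $\bL$, whose virtual modules are determined by their characters. Comparing (a) and (b) proves the theorem.
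\end{proof}

\begin{lem}\label{lem:levi}
An endoscopic equivalence $\EE$ for $\bG$ induces an endoscopic equivalence $\EE_\bL$ for $(\bL,\dot w\sigma)$. The resulting identifications of traces with $q^{-1}$-traces commute with $\res$.
\end{lem}

\begin{proof}
As $\EE$ preserves indices, it restricts to a graded monoidal equivalence $\EE_\bL:\sS(\bL)\to\sS^\star(\bL)$. It also restricts to an equivalence between the two pairs of bimodule categories $\sS_<\subseteq\sS_\leqslant$, provided the right action in case (B) is twisted by $q^{-\deg}$. By Lemma \ref{lem:quotient} we get an equivalence of bimodule categories $\overline\EE:\sS(\bL)\to\sS^\star(\bL)$, which sends each $1_t$ to a shift of $1_t$.

Choose homogeneous isomorphisms $\overline\EE(1_t)\cong1_t$. The left module structure then identifies $\overline\EE$ with $\EE_\bL$. The right module structure, evaluated at the unit, becomes a monoidal isomorphism
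\[
\EE_\bL\circ\dot w\sigma\cong\dot w\sigma\circ q^{-\deg}\circ\EE_\bL.
\]
The isomorphism $V\to V^\star$ commutes with $W_I$ and $w\phi$, so $\EE_\bL$ is endoscopic. The last statement holds because $\res$ is defined in terms of the pair $\sS_<\subseteq\sS_\leqslant$.
\end{proof}

\section{Changing the Frobenius Endomorphism}\label{sec:changing}

In this section $\cA$ and $\Lambda$ refer to case (B).

\begin{prop}\label{prop:flat}
The algebra $\cA$ is $\Lambda$-free of finite rank. Its specialisation $\cA_v$ is defined and semisimple for all but finitely many $v\in\CC^\times$, and in particular for $v=1$ and $v=q^{-1}$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:span} there is a surjection $\Lambda^d\to\cA$, where $d=\sum d(E_x,E_y)$. Choose $n_0\geqslant1$ so that $\phi^{n_0}=1$ and $\sigma^{n_0}$ fixes $\mathfrak o$ pointwise. Let $n\geqslant1$ be congruent to $1$ modulo $n_0$. Then $\sigma^n=q^{n-1}\sigma$ on $V^\star$. By Proposition \ref{prop:soergel}, the autoequivalence $\sigma^n$ of $\sS^\star$ is monoidally isomorphic to $\sigma\circ v_n^{\deg}$, where $v_n=q^{(n-1)/2}$.

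Hence $\cA_{v_n}$ is the algebra $\cA_1$ attached to the Frobenius endomorphism $F^n$. The numbers $d(K,K')$ are the same for $F$ and $F^n$, because $\sigma^n\Delta_y\cong\sigma\Delta_y$. So Proposition \ref{prop:hom}, applied to $F^n$, gives $\dim\cA_{v_n}=d$. Every element of the kernel of $\Lambda^d\to\cA$ thus vanishes at infinitely many points, and so $\cA$ is free.

By \eqref{eq:scalars}, both $1$ and $q^{-1}$ are points of $\operatorname{Spec}\Lambda$. The algebra $\cA_1$ is semisimple by Proposition \ref{prop:hom}. So is $\cA_{q^{-1}}$, since an endoscopic equivalence identifies it with the algebra $\cA_1$ of case (A). Finally, the discriminant of the trace form of $\cA$ is a nonzero element of $\Lambda$, so it has finitely many zeros.
\end{proof}

\begin{pa}\label{pa:path}
For a given $q$ there are only countably many triples $(\bG^\star,F,\mathfrak o)$ up to isomorphism. The complement of a countable subset of $\CC$ is path connected. We may therefore fix a path $v:[0,1]\to\CC^\times$ from $q^{-1}$ to $1$ along which \emph{all} the algebras $\cA_v$ are defined and semisimple.

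Over the locus where $\cA_v$ is semisimple, its irreducible characters form a finite covering space. So a simple $q^{-1}$-trace $f_0$ extends uniquely to a family of simple $v(x)$-traces $f_x$, for $0\leqslant x\leqslant1$, such that $\operatorname{Tr}(e\mid f_x)$ is continuous in $x$ for every symbol $e$. The map $f_0\mapsto f_1$ is a bijection on isomorphism classes, which we call \emph{transport}. We define $J_\EE$ to be the composite
\[
\{\text{simple traces on }\sS\}\xrightarrow{\ \EE\ }\{\text{simple }q^{-1}\text{-traces on }\sS^\star\}\xrightarrow{\text{ transport }}\{\text{simple traces on }\sS^\star\}.
\]
\end{pa}

\begin{proof}[Proof of Theorem \ref{thm:transfer}\textup{(a)--(c)}]
Existence was shown in \ref{pa:endoscopic}.

(a) Up to an inner automorphism, a diagonal automorphism is conjugation by an $F$-fixed element of $\bT/Z(\bG)$. It induces a graded monoidal autoequivalence of $\sS$ that commutes with $\sigma$, fixes $R$ and the isomorphism class of each $E_y$, and permutes the $f_\chi$ as it permutes the characters $\chi$. Its composite with $\EE$ is again endoscopic.

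(b) For a torus, the trace of the character attached to $t$, or of the pair $(t,1)$, is the only simple trace that is nonzero on $1_t$. Both $\EE$ and transport preserve $\dim f(1_t)$.

(c) By Lemma \ref{lem:levi} it suffices to show that transport commutes with $\res$. Let $f_x$ be a family as in \ref{pa:path}, and let $g_{1,x},\dots,g_{k,x}$ be all such families for $\bL$. Write
\[
\res[f_x]=\sum_im_i(x)[g_{i,x}],\qquad m_i(x)\in\mathbb Z.
\]
By \eqref{eq:character}, the character of the left side at any symbol is continuous in $x$. The characters of the $g_{i,x}$ are continuous in $x$ and linearly independent for each $x$. Hence each $m_i$ is continuous, and therefore constant.
\end{proof}

\section{Uniqueness}\label{sec:unique}

\begin{pa}
Let $\Psi$ be a graded monoidal autoequivalence of $\sS^\star$, together with a monoidal isomorphism $\nu:\Psi\sigma\cong\sigma\Psi$. Assume that $\Psi$ fixes each $E_y$ up to shift, and that it acts on all the rings $\End(1_t)$ through one element $z\in\mathrm{GL}(V^\star)$ commuting with $W$ and $\phi$. Since $\Psi$ commutes with $v^{\deg}$, it permutes the simple $v$-traces for every $v$. It does so continuously, hence compatibly with transport.
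\end{pa}

\begin{lem}\label{lem:rigid}
If $\Psi$ fixes $f_{(s,1)}$, then it fixes $f_{(s,\psi)}$ for every $\psi$.
\end{lem}

\begin{proof}
We identify $\sS^\star$ with $\sB^\star$.

(a) The centraliser of $\langle W,\phi\rangle$ in $\mathrm{GL}(V^\star)$ is a product of general linear groups, so it is connected. It acts on $\sB^\star$ by twisting, commuting with $\sigma$. It also acts algebraically on every Bott--Samelson bimodule and every $R_{w_\beta}$, compatibly with tensor products. Choose an additive generator of $\sB^\star$ built from these bimodules. The group then acts algebraically on the endomorphism algebra of this generator in $\sT$, specialised at $v=1$. That algebra is semisimple, and a connected group fixes its central idempotents. So twisting by $z$ fixes all simple traces, and we may assume that $z=1$.

(b) Choose homogeneous isomorphisms $\Psi(D_\beta)\cong D_\beta$. For $M\in\sB^\star_\beta$ we obtain natural isomorphisms of bimodules
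\[
M=\Hom(D_\beta,M)\cong\Hom(D_\beta,\Psi M)=\Psi M.
\]
So we may assume that the underlying functor of $\Psi$ is the identity. Its monoidal constraint on $D_\beta\otimes_RD_\gamma$ is a homogeneous automorphism. It therefore multiplies $1\otimes1$, which spans the lowest degree, by a scalar. By naturality, the constraint is this scalar on $M\otimes_RM'$ for all $M\in\sB^\star_\beta$ and $M'\in\sB^\star_\gamma$. In the same way $\nu$ is a scalar on each block.

Hence $\Psi$ sends a trace $f$ to the trace $f^\kappa$ that has the same underlying functor, but in which $\tau_{Z,M}$ is multiplied by a scalar $\kappa(\beta,\gamma)$. This scalar depends only on the blocks $\beta$ of $Z$ and $\gamma$ of $M$.

(c) A block $\delta\subseteq{}_tW_{\sigma t}$ corresponds to a connected component of ${}_t\bH_{\sigma t}$, which maps to a single component of $\cZ$. Say that $\delta$ \emph{belongs to $s$} if this is the component of $s$. Each $f_{(s,\psi)}$ vanishes on the blocks that do not belong to $s$.

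Suppose $\delta$ belongs to $s$. By the Lang--Steinberg theorem, $\bB_t\dot w_\delta$ is a single orbit under $\sigma$-conjugation by $\bB_t$. So $\ch(\xi_\delta)$ is a transitive permutation representation of $C_{\bG^\star}(s)^F$, and $f_{(s,1)}(\xi_\delta)$ is a line. An isomorphism $f_{(s,1)}\to f_{(s,1)}^\kappa$ acts on this line by a scalar $c_\delta\neq0$. It commutes with the isomorphisms $\tau_{\xi_\beta,\xi_\gamma}$, so
\[
c_{\gamma\sigma(\beta)}=\kappa(\beta,\gamma)\,c_{\beta\gamma}
\]
whenever $\beta\gamma$ belongs to $s$. These relations say that multiplication by $c_\delta$ on each block $\delta$ is an isomorphism $f_{(s,\psi)}\to f_{(s,\psi)}^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}\textup{(d)}]
Any two choices of $F$-stable Borel pairs are conjugate under $\bG^F\times\bG^{\star F}$, which acts trivially on $\cI(\bG)$ and $\cI^\star(\bG)$. So we may assume that the Borel pairs agree. The categories $\sS$ and $\sS^\star$ are direct products over the $W$-orbits in $\mathfrak o$, and all our constructions respect this decomposition. So we may also assume that both sets $\mathfrak o$ are the orbit determined by $s$.

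Now $\Psi=\EE'\circ\EE^{-1}$ commutes with $\sigma\circ q^{-\deg}$, and hence with $\sigma$. It satisfies the assumptions of this section. Since it is compatible with transport, it induces the permutation $J_{\EE'}\circ J_\EE^{-1}$ of the simple traces on $\sS^\star$. The statement follows from Lemma \ref{lem:rigid}.
\end{proof}

\end{document}
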